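\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\def\bC{{\mathbb C}}
\def\bP{{\mathbb P}}
\def\bQ{{\mathbb Q}}
\def\cO{{\mathcal O}}
\def\fg{{\mathfrak g}}
\DeclareMathOperator{\rk}{rk}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Degeneracy of entire curves via null foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Green-Griffiths-Lang conjecture, in every dimension, for the varieties of general type which are not dominated by an exotic foliation. This means a foliation with non-algebraic leaves whose tangent bundle has slope zero, and whose normal bundle has only negative slopes, for some movable class. The basic examples are the tautological foliations of irreducible quotients of the bidisk. Foliations with the same slopes, algebraic or not, also account for the failure of Lang's conjecture modulo large primes.
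\end{abstract}

\maketitle

\section{Introduction}
The central problem on entire curves in projective varieties is due to Green-Griffiths \cite{GG80} and Lang.

\begin{conjecture}\label{GGL}
On a projective manifold $X$ of general type, the union of the non-constant entire curves $f:\bC\to X$ is not Zariski dense.
\end{conjecture}

For surfaces the known approach has two steps. One first shows that the curves are tangent to a foliation, and then one studies its leaves. Bogomolov \cite{Bo77} and McQuillan \cite{McQ98} carried this out when $c_1^2>c_2$, and Rousseau \cite{Rou} did so for orbifold surfaces under the corresponding inequality. Guo, Hou and Xie \cite{GHX1} have recently announced a proof for all surfaces of general type. They obtain their foliation from a single differential equation, and this requires $\dim X=2$.

In higher dimension, Demailly \cite{De11} proved that entire curves always satisfy differential equations. He deduced Conjecture \ref{GGL} when the directed structures induced on the subvarieties of the jet spaces of $X$ satisfy a general type condition \cite{De15}. This hypothesis involves all distributions, integrable or not. Moreover, no argument of this kind applies to a variety dominated by a product of curves, since the base locus of the jet differentials then dominates $X$ (Diverio-Rousseau \cite{DR}).

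Here we show that neither non-integrable distributions nor algebraic families of subvarieties are obstructions. What remains is one very special kind of foliation.

By a \emph{movable class} on a projective manifold $Z$ we mean an additive function $\deg$ on the line bundles of all smooth birational models of $Z$, compatible with pull-back and non-negative on effective divisors. A subspace of the generic fiber of a vector bundle extends to a subbundle on some model. It therefore has a degree and extremal slopes $\mu_{\min}$, $\mu_{\max}$. A foliation $G$ on $Z$ defines in this way a subbundle $G_{Z'}\subset T_{Z'}$ for every birational model $Z'$.

\begin{definition}\label{null}
A \emph{null foliation over $X$} is a foliation $G$ of positive rank on a projective manifold $Z$, together with a surjective morphism $\pi:Z\to X$ whose differential is generically injective on $G$, such that for some movable class
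\begin{enumerate}
\item $\deg\pi^*H>0$ for $H$ ample on $X$,
\item $\mu_{\min}(G_{Z'})\geq0$ for every birational model $Z'$, and $\inf_{Z'}\deg G_{Z'}=0$,
\item the conormal bundle $G^\perp\subset\Omega_Z$ is non-zero and $\mu_{\min}(G^\perp)>0$.
\end{enumerate}
It is \emph{exotic} if its general leaf is not algebraic.
\end{definition}

\begin{example}\label{bidisk}
Let $X$ be a smooth compact quotient of the bidisk with $T_X=G\oplus G'$. The class $c_1(G^*)$ is nef, has square zero and is positive on $G'^*$. Hence $G$ is null. It is algebraic for a product of curves and exotic for an irreducible quotient.
\end{example}

All the exotic foliations we know are built from locally symmetric varieties of higher rank. For foliations on surfaces, compare the classification of Brunella and McQuillan \cite{Br03}, \cite{McQ08}. Our main result is

\begin{thma}
Let $X$ be a complex projective manifold of general type, of any dimension, over which there is no exotic foliation. Then there is a proper subvariety $Y\subsetneq X$ containing every non-constant entire curve, and the image of every holomorphic map from a punctured disk with an essential singularity.
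\end{thma}

For a single curve the proof gives the first step of the two-dimensional approach in all dimensions, with control of all the slopes.

\begin{thmb}
Let $X$ be a complex projective manifold of general type. Every Zariski dense entire curve in $X$ lifts to a Zariski dense entire curve tangent to an exotic foliation over $X$. The class in Definition \ref{null} can be taken to be a limit of the normalized characteristic functions of the curve.
\end{thmb}

The same argument explains a phenomenon in positive characteristic. Fermat surfaces of general type are unirational modulo infinitely many primes \cite{Sh}. They are dominated by products of curves, so there are null foliations over them. This is a general fact.

\begin{thmc}
Let $X$ be a smooth projective variety of general type over $\overline\bQ$, over which there is no null foliation. Then there is a proper subvariety $Y\subsetneq X$ such that, at every place of large residue characteristic, the reduction of $Y$ contains all rational and elliptic curves of the reduction of $X$. In particular, there is a null foliation over every variety of general type which is uniruled modulo infinitely many primes.
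\end{thmc}

We do not prove Conjecture \ref{GGL}. We do not classify exotic foliations, and we do not exclude that a singular one has a Zariski dense entire curve in a leaf. Theorem A reduces the conjecture for $X$ to a purely algebraic question. Proposition \ref{converse} shows that jet differentials give no further constraint along the leaves.

The proof combines two opposite inequalities. Directions in which the curve has algebraically independent derivatives have non-negative degree. Integrable directions cannot have positive degree on all models, since $X$ is not uniruled. Together they force the positive part of the cotangent bundles of a tower of varieties over $X$ to have finite rank. This part is the conormal bundle of the foliation.

The first inequality rests on Demailly's observation that most jet monomials have nearly the same degree in each coordinate \cite{De11} (see \cite{Cad} for an algebraic treatment). A form of it on surfaces is in \cite{GHX2}, whose account of OpenAI's Witt jets suggested our use of the lowest Taylor term of an auxiliary polynomial. The second is a variant of the theorem of Miyaoka-Mori \cite{MM}. We took the idea of turning truncated jets into exact rational curves from a proof of that theorem mentioned in \cite[\S1.6]{GHX3}. Deducing integrability from slopes goes back to Miyaoka (see \cite{CP}). The descending flag in section 5 comes from control theory \cite{AMP}, and our movable classes are a form of the globally valued fields of \cite{BDHS}.

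Section 2 sets up slopes on differential fields. Sections 3 and 4 prove the two inequalities, and section 5 constructs the foliation. Section 6 gives the applications to holomorphic maps, and section 7 treats reductions modulo $p$.

\section{Slopes on differential fields}
Until the end of section 5, $k$ is an algebraically closed field of characteristic zero, $X$ is a smooth projective variety of general type over $k$, and $H$ is a very ample line bundle on $X$.

\subsection{Movable classes}
Let $K$ be an extension of $k$, not necessarily finitely generated. A \emph{model} is a smooth projective variety $Z$ with an embedding $k(Z)\subset K$. We say that $Z'$ \emph{dominates} $Z$ if $k(Z)\subset k(Z')$ and this inclusion comes from a morphism. Any two models are dominated by a third one. We omit pull-backs from the notation.

A \emph{movable class} on $K$ is a real-valued additive function $\deg$ on the line bundles of all models, compatible with pull-back and non-negative on effective divisors. On each model it is given by a movable curve class \cite{BDPP}. An effective divisor of degree zero is called \emph{negligible}. Every divisor supported on the preimage of a negligible divisor has degree zero.

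A \emph{bundle} is a vector bundle $E$ on some model. Its generic fiber gives a $K$-vector space. Every $K$-subspace extends to a subbundle on a higher model, and we identify the two. A \emph{morphism} $u:E\to F$ is a $K$-linear map which, on some model, is regular outside a negligible divisor. Injectivity and surjectivity refer to the generic fibers. Taking determinants gives
\begin{equation}\label{det}
\deg E\leq\deg\ker u+\deg u(E).
\end{equation}
In particular $u=0$ if $\mu_{\min}(E)>\mu_{\max}(F)$.

Harder-Narasimhan filtrations exist in this setting. Indeed, the supremum $\mu$ of the slopes of subbundles of $E$ is finite, because $E$ embeds in a sum of line bundles. The function $\psi=\deg-\mu\rk$ is non-positive and satisfies
$$\psi(U+U')+\psi(U\cap U')\geq\psi(U)+\psi(U').$$
In the largest rank for which $\sup\psi=0$, two distinct subbundles therefore cannot both have $\psi$ close to $0$. So the supremum is attained, and the usual construction applies. We also have
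\begin{equation}\label{tensor}
\mu_{\max}(E\otimes F)\leq\mu_{\max}(E)+\mu_{\max}(F).
\end{equation}
This is known for a movable class on a fixed projective manifold \cite[Theorem 4.2]{GKP}, and we apply it on a model carrying a given subbundle of $E\otimes F$.

\subsection{Differential fields}
The following definition records what we need from Nevanlinna theory. Its last condition is the logarithmic derivative lemma.

\begin{definition}\label{field}
A \emph{polarized differential field over $X$} is an extension $K$ of $k(X)$, with a $k$-derivation $D$ and a movable class, such that
\begin{enumerate}
\item $D$ is non-zero on $k(X)$, and $K$ is generated by the $D^jk(X)$, $j\geq0$,
\item $\deg H>0$,
\item for every $g\in K$ there is a model, on which $g$ is a morphism to $\bP^1$, such that $Dg$ is regular outside the poles of $g$ and a negligible divisor.
\end{enumerate}
\end{definition}

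We fix such a field until the end of section 5. Applying (3) repeatedly to the coordinates of finitely many affine charts of a model $Z$, we see that each $D^j$ is a differential operator on $Z$ which is regular outside a negligible divisor of a higher model. In particular $D:\Omega_Z\to\cO$ is a morphism.

\begin{remark}\label{descent}
Let $s$ be a rational section of a vector bundle $E$ on a model $Z$. If $s$ is regular outside a negligible divisor of some higher model, the same holds on a birational model of $Z$. Indeed, resolve the map $Z\dashrightarrow\bP(E\oplus\cO)$ given by $s$. The pull-back of the hyperplane at infinity is then the exact polar locus of $s$ on every higher model.
\end{remark}

\section{Jet differentials and independent derivatives}
Put $h_\ell=1+\frac12+\dots+\frac1\ell$.

\begin{proposition}\label{free}
Let $Y$ be a model and $x_1,\dots,x_m$ a transcendence basis of $k(Y)$. Suppose that $Dx_a\in k(Y)$ for $a\leq c$, and that the $D^lx_i$, for $i>c$ and $l\geq1$, are algebraically independent over $k(Y)$. Then
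$$\deg\big(\Omega_Y/\langle dx_1,\dots,dx_c\rangle\big)\leq0.$$
\end{proposition}

\begin{proof}
Write $\varphi_a=Dx_a$. Let $Y'\to Y$ be a birational model on which the subspaces $\langle dx_1,\dots,dx_i\rangle$ form a flag of subbundles of $\Omega_Y$, with graded line bundles $L_1,\dots,L_m$. Choose an ample effective divisor $S$ on $Y'$ outside which $Y'\to Y$ is an isomorphism, the $x_i$ are \'etale coordinates and the $\varphi_a$ are regular. Fix a rational number $\varepsilon>0$, and then $\eta>0$ small with respect to $\varepsilon$. The constants $C,\kappa>0$ below do not depend on the integers $\ell$ and $N$.

\emph{Step 1: typical monomials.}
Consider the $w$ monomials $\beta$ of weight $N$ in a variable $t$ of weight $1$ and variables $z_{il}$ of weight $l$, where $1\leq i\leq m$ and $1\leq l\leq\ell$. Let $|\beta|$ be the total degree of $\beta$, and $b_i$ its degree in $z_{i1},\dots,z_{i\ell}$. Choose an integer
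$$M=\frac{Nh_\ell}{m\ell+1}+O(1)$$
with $\varepsilon M$ integral. Call $\beta$ \emph{typical} if $|b_i-M|\leq\eta M$ for all $i$.

As $N\to\infty$, the exponents, multiplied by their weights and divided by $N$, equidistribute on the simplex with $m\ell+1$ barycentric coordinates. These coordinates have mean $1/(m\ell+1)$, variance at most $1/(m\ell+1)^2$, $L^q$-norm at most $q/(m\ell+1)$ for integers $q\geq1$, and negative covariances. So in the limit $b_i/M$ has mean $1$ and variance at most $2/h_\ell^2$, and $|\beta|/M$ is bounded in $L^{2m}$ independently of $\ell$. The inequalities of Chebyshev and Cauchy-Schwarz give
\begin{equation}\label{atypical}
\lim_{\ell\to\infty}\limsup_{N\to\infty}\frac{1}{wM^m}\sum_{\beta\text{ not typical}}(M+|\beta|)^m=0.
\end{equation}

\emph{Step 2: sections.}
Let $E^{GG}_{\ell,N}\Omega_Y$ be the Green-Griffiths bundle of jet differentials of order $\ell$ and weight $N$. On $Y'$ put
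$$\mathcal E=\bigoplus_{N'\leq N}t^{N-N'}E^{GG}_{\ell,N'}\Omega_Y,\qquad \mathcal T=\varepsilon MS-M\sum_iL_i.$$
The bundle $\mathcal E\otimes\mathcal T$ has a filtration whose graded pieces are the line bundles $\varepsilon MS+\sum(b_i-M)L_i$, one for each $\beta$. For typical $\beta$ and large $N$, such a bundle has $h^0\geq\kappa M^m$, and $h^1=0$ by Kodaira vanishing. For every $\beta$ it has $h^1\leq C(M+|\beta|)^m$. Summing $h^0-h^1$ and using (\ref{atypical}), we get for $N\gg\ell\gg0$
\begin{equation}\label{sections}
h^0(Y',\mathcal E\otimes\mathcal T)\geq\tfrac12\kappa wM^m.
\end{equation}

\emph{Step 3: the auxiliary polynomial.}
Denote by $g^{(l)}$ the $l$-th formal derivative of a function $g$, which is a function on the jet space. Outside $S$, the variable $t$ and
$$z_{al}=x_a^{(l)}-t\varphi_a^{(l-1)}\quad(a\leq c),\qquad z_{il}=x_i^{(l)}\quad(i>c)$$
are weighted homogeneous polynomial coordinates. In $\varphi_a^{(l)}$, the coefficient of a monomial of degree $s$ in the jets of $x$ is a constant multiple of a partial derivative of $\varphi_a$ of order $s$. Its poles are thus bounded by $C(s+1)S$.

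It follows by induction on $l$ that, when $x_a^{(l)}$ is written in the new coordinates, the coefficients in degree $e$ have poles bounded by $C(2e-1)S$. Indeed, substituting terms of degrees $e_1,\dots,e_s$ in $t\varphi_a^{(l-1)}$ gives degree $e=1+\sum e_j$, and
$$C(s+1)+\sum C(2e_j-1)=C(2e-1).$$
The partial derivatives of the coordinates of finitely many charts of $Y$ satisfy the same kind of bound. Hence, after increasing $C$, the coefficient of the new monomial $\beta$ in a section of $\mathcal E\otimes\mathcal T$ belongs to $H^0(Y',C(M+|\beta|)S)$.

By (\ref{atypical}) and (\ref{sections}), for $N\gg\ell\gg0$ there is therefore a non-zero section $P$ all of whose monomials in $t,z$ are typical.

\emph{Step 4: the lowest Taylor term.}
Set $t=1$. The derivation $D$ defines a $K$-point $p$ of the jet space $J_\ell Y$, which is regular outside a negligible divisor of some model. Pull back $\Omega_{J_\ell Y/Y}$ by $p$, and extend it to a bundle $\mathcal N$ after blowing up over this divisor. The order of jets filters $\mathcal N$, with graded pieces $\Omega_Y$ outside the divisor.

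At $p$, the $z_{al}$ with $a\leq c$ vanish, and the other $z_{il}$ are algebraically independent over $k(Y)$. Write $P=\sum_\gamma P_\gamma z^\gamma$ as a polynomial in the $z_{al}$, $a\leq c$. Then $P_\gamma(p)\neq0$ whenever $P_\gamma\neq0$. If $\nu$ is the least $|\gamma|$ which occurs, the lowest Taylor term of $P$ at $p$ is
$$\sum_{|\gamma|=\nu}P_\gamma(p)\,(dz)^\gamma.$$
This is a non-zero morphism $\cO\to S^\nu\mathcal C\otimes\mathcal T$, where $\mathcal C\subset\mathcal N$ is the subbundle spanned by the $dz_{al}$, $a\leq c$.

Order these generators first by $l$ and then by $a$. Since $dz_{al}\equiv dx_a^{(l)}$ modulo jets of lower order, the graded piece of $\mathcal C$ with index $(l,a)$ has a non-zero morphism to $L_a$. So its degree is at most $\deg L_a$. The Taylor term has non-zero image in a graded piece of $S^\nu\mathcal C\otimes\mathcal T$ indexed by some $\gamma$ which occurs in $P$. Thus, for a typical $\beta$,
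$$0\leq\deg\mathcal T+\sum_{a\leq c}b_a\deg L_a.$$
Dividing by $M$ we obtain
$$\sum_{i>c}\deg L_i\leq\varepsilon\deg S+\eta\sum_{a\leq c}|\deg L_a|.$$
Now let $\eta$ and $\varepsilon$ tend to zero.
\end{proof}

\section{Jets and rational curves}
Let $L\subset K$ be a subfield containing $k(X)$. Let $\partial_1,\dots,\partial_r$, with $r\geq1$, be commuting $k$-derivations of $L$ such that $\partial_iy_j=\delta_{ij}$ for some $y_1,\dots,y_r\in k(X)$. Denote by $\fg$ their $L$-span. In this section all models dominate $X$ and have their function field in $L$.

For each model $Z$ we get a subbundle $\fg_Z\subset T_Z$ of rank $r$. If $Z'$ dominates $Z$, the differential $\fg_{Z'}\to\fg_Z$ is generically bijective, so $\deg\fg_{Z'}\leq\deg\fg_Z$. For a basis $\xi$ of $\fg$ we write $\xi^a=\xi_1^{a_1}\cdots\xi_r^{a_r}$.

\begin{lemma}\label{poles}
Suppose that $\inf_Z\deg\fg_Z$ is finite, and let $\varepsilon>0$ and $\ell\geq1$. There are a model $Z_0$, a model $Z_1$ carrying $\fg_{Z_0}$, and an effective divisor $\Delta$ of degree at most $\varepsilon$ on a higher model, with the following property. For every local regular function $g$ on $X$, every local frame $\xi$ of $\fg_{Z_0}$ on $Z_1$ and $|a|\leq\ell$, the poles of $\xi^ag$ are bounded by $2\ell\Delta$.
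\end{lemma}

\begin{proof}
Choose $Z_0$ with $\deg\fg_{Z_0}$ within $\varepsilon$ of the infimum. Let $Z_{j+1}$ dominate $Z_j$ and carry $\fg_{Z_j}$, and let $\Delta_j$ be the zero divisor on $Z_{j+1}$ of $\det\fg_{Z_j}\to\det\fg_{Z_0}$. Then $\Delta_j\leq\Delta_{j+1}$ and $\deg\Delta_j\leq\varepsilon$.

If $s_j$ is a local equation of $\Delta_j$, Cramer's rule shows that $s_j\xi_i$ is a section of $\fg_{Z_j}$. It therefore maps $\cO_{Z_j}$ to $\cO_{Z_{j+1}}$. By the Leibniz rule, $\xi_i$ maps $s_j^{-2j}\cO_{Z_{j+1}}$ to $s_{j+1}^{-2j-2}\cO_{Z_{j+2}}$. Take $\Delta=\Delta_\ell$.
\end{proof}

\begin{proposition}\label{bend}
We have $\inf_Z\deg\fg_Z\leq0$.
\end{proposition}

\begin{proof}
Suppose that the infimum $\eta$ is positive. Embed $X$ by $|H|$ and let $d\geq2$ bound the degrees of a system of equations. Let $x=(x_b)$ be homogeneous coordinates of the generic point. Fix $\ell$ and put
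$$A=L[u_{ij}:0\leq i\leq r,\ 1\leq j\leq\ell],$$
where $u_{ij}$ has weight $j$. With $u_i(t)=\sum_ju_{ij}t^j$, define vectors $c_j=(c_{jb})$ of weight $j$ by
\begin{equation}\label{arc}
\big(1+u_0(t)\big)\sum_a\frac{u_1(t)^{a_1}\cdots u_r(t)^{a_r}}{a!}\,\partial^ax\equiv\sum_{j=0}^\ell c_jt^j\pmod{t^{\ell+1}}.
\end{equation}
This jet satisfies the equations of $X$. The vectors $x,\partial_1x,\dots,\partial_rx$ are independent, so the $c_{jb}$ generate $A$.

\emph{Step 1: a basis of low degree.}
Let $\mathfrak c\subset A$ be the ideal generated by the $c_{jb}$ with $j>\ell/d$. Let $\mathfrak n$ be generated by $\mathfrak c$ and the $2\times2$ minors of the matrices $(c_0,c_j)$.

At a zero of $\mathfrak c$ over $\overline L$, the polynomial $\sum c_jt^j$ has degree at most $\ell/d$. It then satisfies the equations of $X$ exactly, and defines a map $\bP^1\to X_{\overline L}$ through the generic point. As $X$ is not uniruled, this map is constant. Hence $\mathfrak n^{s_0}\subset\mathfrak c$ for some $s_0$.

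Modulo $\mathfrak n$, the element $q_j=c_{jb}/x_b$ does not depend on $b$, and the $q_j$ generate $A/\mathfrak n$. Filter $A$ by the ideals $\mathfrak c^i\mathfrak n^s+\mathfrak c^{i+1}$, where $i\geq0$ and $0\leq s<s_0$. Each graded piece is an $A/\mathfrak n$-module, generated by products of $i$ generators of $\mathfrak c$ and $s$ minors. So the part $A_N$ of weight $N$ has a basis
$$\Pi_1q^{\gamma_1},\dots,\Pi_wq^{\gamma_w}$$
adapted to the filtration, where $\Pi_\nu$ is a homogeneous polynomial over $k$ in $c_0,\dots,c_\ell$ of degree at most $Nd/\ell+2s_0$. Let $\lambda$ be the sum of these degrees.

Let $W\in L^*$ be the determinant of this basis with respect to the monomials in the $u_{ij}$. Changing $b$ modifies the basis by a unipotent matrix, so $W$ does not depend on $b$.

\emph{Step 2: $W$ is a tensor.}
In (\ref{arc}), replace $x$ by $gx$ with $g\in L^*$, and $\partial^a$ by $\xi^a$ for another basis $\xi$ of $\fg$. The homomorphism $\sum u^a\xi^a/a!:L\to L[[u_1,\dots,u_r]]$ equals $\sum v^a\partial^a/a!$, where $y_j+v_j$ is the image of $y_j$. Indeed, the coefficients of both are differential operators in the $\partial_i$, and they agree on $k[y]$.

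Thus the new $c_j$ are the $g\,\theta(c_j)$, where $\theta$ is the automorphism of $A$ induced by a formal change of the coordinates $u_0,\dots,u_r$. The linear part of this change has determinant $J=\det(\xi_iy_j)$. The map $\theta$ is triangular with respect to the degree in the $u_{ij}$. Its determinant on $A_N$ is therefore $J^e$, where $e$ is the sum, over the monomials of weight $N$, of their degrees in $u_{11},\dots,u_{1\ell}$.

So $W$ is multiplied by $g^\lambda J^e$. In other words, $W$ is a non-zero rational section of $H^\lambda\otimes(\det\fg^*)^e$.

\emph{Step 3: conclusion.}
Take the data of Lemma \ref{poles}. In a local frame $\xi$, and with $x$ regular and normalized by $x_b=1$, the section $W$ is a polynomial in the $\xi^ax$ whose degree does not depend on $\varepsilon$. Hence
$$\lambda\deg H-e\deg\fg_{Z_0}+O(\varepsilon)\geq0,$$
and letting $\varepsilon\to0$ gives $e\eta\leq\lambda\deg H$. We have $\lambda/w\leq Nd/\ell+2s_0$. By equidistribution on the simplex, $e/w\sim Nh_\ell/((r+1)\ell)$ as $N\to\infty$. Therefore
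$$\eta\,h_\ell\leq(r+1)\,d\deg H,$$
which is false for large $\ell$.
\end{proof}

\section{The positive part of the cotangent bundle}
We can now prove the algebraic statement behind Theorems A, B and C.

\begin{theorem}\label{main}
Let $K$ be a polarized differential field over $X$. There are a model $Z$ dominating $X$ and a foliation $G$ on $Z$, null over $X$ for the class of $K$, such that $D$ annihilates $G^\perp$.
\end{theorem}

\subsection{Negative models}
For a model $Z$, let $P_Z\subset T_Z$ be the largest subbundle with $\mu_{\min}\geq0$. Its degree $\delta(Z)\geq0$ is the maximal degree of a subbundle of $T_Z$. Its annihilator $\Theta_Z\subset\Omega_Z$ is the largest subbundle with $\mu_{\min}>0$. If $Z'$ dominates $Z$, then $\Theta_Z\subset\Theta_{Z'}$ inside $\Omega_{K/k}$. The morphism $D:\Omega_Z\to\cO$ vanishes on $\Theta_Z$. Since $K_X$ is big, we have $\deg K_X>0$, so $\Theta_X\neq0$.

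Call $Z$ \emph{negative} if it dominates $X$ and every non-zero subbundle of $\ker(T_Z\to T_X)$ has negative degree. By (\ref{det}), $\delta$ does not increase when one negative model is replaced by a higher one. Birational modifications of negative models are negative. So is a model of the compositum of two negative models which dominates both, because its tangent bundle injects into the sum of theirs.

If $Z$ is negative, then $P_Z$ is carried by a negative model. To see this, resolve the closure of the $K$-point defined by $P_Z$ in the Grassmann bundle of $T_Z$. For the resulting model $Z'$, the kernel of $T_{Z'}\to T_Z$ injects into $P_Z^*\otimes(T_Z/P_Z)$, whose slopes are negative by (\ref{tensor}).

Let $L_0\subset K$ be the union of the function fields of the negative models, and let $\Theta$ be the union of their $\Theta_Z$. This subspace of $\Omega_{L_0/k}\otimes K$ is defined over $L_0$. Let $\mathfrak p$ be the space of $k$-derivations of $L_0$ which annihilate it.

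\begin{lemma}\label{bracket}
The space $\mathfrak p$ is closed under the Lie bracket.
\end{lemma}

\begin{proof}
Let $Z$ be negative, and let $Z'$ be a higher negative model carrying $\Theta_Z$. Local sections $\omega$ of $\Theta_Z$ are regular $1$-forms on $Z'$ which vanish on $P_{Z'}$. So $\omega\mapsto d\omega|_{P_{Z'}}$ is linear and defines a morphism $\Theta_Z\to\bigwedge^2P_{Z'}^*$. It is zero, since the target has $\mu_{\max}\leq0$ by (\ref{tensor}). Hence $\omega([\xi,\xi'])=0$ for $\xi,\xi'\in\mathfrak p$.
\end{proof}

Put $Q_Z=\ker(P_Z\to T_X)$. For $Z$ negative we have $\deg Q_Z\leq0$, with equality only if $Q_Z=0$.

\begin{proposition}\label{small}
For every $\varepsilon>0$, every negative model is dominated by a negative model $Z$ with $\delta(Z)-\deg Q_Z\leq\varepsilon$.
\end{proposition}

\begin{proof}
Let $r$ be the rank of the image of $\mathfrak p$ in $T_X$. It is positive, because $D$ annihilates $\Theta$ but not $\Omega_X$. Choose $y_1,\dots,y_r\in k(X)$ and $\partial_1,\dots,\partial_r\in\mathfrak p$ with $\partial_iy_j=\delta_{ij}$. Let $\mathfrak k\subset\mathfrak p$ consist of the derivations which annihilate all the $y_j$, or equivalently $k(X)$. Let $L\subset L_0$ be its field of constants.

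By Lemma \ref{bracket}, the brackets $[\partial_i,\partial_j]$ and $[\mathfrak k,\partial_i]$ lie in $\mathfrak k$. So the $\partial_i$ preserve $L$ and commute on it. Proposition \ref{bend} gives a model $Z_0$, with $k(Z_0)\subset L$, such that $\deg\fg_{Z_0}\leq\varepsilon$.

The space $\fg_{Z_0}$ is the image of $\mathfrak p$ in $T_{Z_0}$, that is, the annihilator of $\Theta\cap\Omega_{Z_0}$. It is therefore the image of $P_Z$ for all sufficiently high negative models $Z$. As $\fg_{Z_0}$ injects into $T_X$, the kernel of $P_Z\to\fg_{Z_0}$ is $Q_Z$. We conclude by (\ref{det}).
\end{proof}

\subsection{Finiteness}
The derivation $D$ acts on $\Omega_{K/k}$ by the Lie derivative:
$$D(g\,dh)=Dg\,dh+g\,d(Dh).$$

\begin{proposition}\label{finite}
The space $\Theta$ has finite dimension.
\end{proposition}

\begin{proof}
Let $Z$ be a model dominating $X$. Let $K_j$ be the field generated by the $D^ik(Z)$, $i\leq j$, and put $\Omega_j=\Omega_{K_j/k}\otimes K$. Then $D$ induces $K$-linear surjections $\Omega_j/\Omega_{j-1}\to\Omega_{j+1}/\Omega_j$. They are bijective for $j\geq j_0$, say. Put $F_j=\Omega_j$ for $j\geq j_0$, and define for all integers $i$
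$$F_{i-1}=\{\omega\in F_i: D\omega\in F_i\}.$$
The two definitions agree where both apply, and $D$ induces $K$-linear injections
$$F_i/F_{i-1}\longrightarrow F_{i+1}/F_i.$$
As $i\to-\infty$ the $F_i$ stabilize at a subspace $E$. It is the largest finite-dimensional $D$-stable subspace of $\Omega_{K/k}$. In particular it does not depend on $Z$. We shall prove that $\Theta\subset E$.

Choose $j>j_0$ so large that all the $F_i$, $i\leq j$, are defined over $K_j$. For a model $Y$ with function field $K_j$, denote by $V_{i,Y}$ the subquotient $F_i/F_{i-1}$ of the bundle $\Omega_Y$. We claim that
\begin{equation}\label{claim}
\mu_{\max}(V_{i,Y})\leq\delta(Z)\quad\text{for all }i\leq j\text{ and all such }Y.
\end{equation}
If $Y'$ is a higher birational model, then $V_{i,Y}\to V_{i,Y'}$ is an injective morphism. So we may replace $Y$ by $Y'$. We argue by descending induction on $i$.

For $i=j$, complete a transcendence basis of $K_{j-1}$ to one of $K_j$. By the choice of $j_0$, Proposition \ref{free} applies and gives $\deg V_{j,Y}\leq0$. The operator $D^j$ on $Z$ is defined over $K_j$. By Remark \ref{descent} we may assume that it is regular outside a negligible divisor of $Y$. Then $dg\mapsto d(D^jg)$ is a surjective morphism $\Omega_Z\to V_{j,Y}$. Hence the dual of any quotient of $V_{j,Y}$ injects into $T_Z$, and such a quotient has degree at least $-\delta(Z)$. So every subbundle of $V_{j,Y}$ has degree at most $\delta(Z)$.

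Now let $i<j$, and let $Y'$ be a birational model carrying $F_i\subset\Omega_Y$. A local section $\omega$ of this subbundle is a regular $1$-form on $Y'$, and
$$D\omega=\iota_Dd\omega+d\big(\omega(D)\big).$$
The first term is a section of $\Omega_{Y'}$ which is regular outside a negligible divisor. The linear form $\omega\mapsto\omega(D)$ on $F_i$ is defined over $K_j$, because $F_i\subset\Omega_{j-1}$. By Remark \ref{descent} it is regular outside a negligible divisor of a birational model $Y''$ of $Y'$. Outside this divisor the second term is a regular section of $\Omega_{Y''}$. Thus $D$ gives an injective morphism $V_{i,Y}\to V_{i+1,Y''}$, and (\ref{claim}) follows.

Consequently $\mu_{\max}(\Omega_Y/E)\leq\delta(Z)$. Given a negative model $Z_1$, Proposition \ref{small} lets us choose $Z$ dominating $Z_1$ with $\delta(Z)<\mu_{\min}(\Theta_{Z_1})$. For $Y$ dominating $Z$, the morphism $\Theta_{Z_1}\to\Omega_Y/E$ is then zero. Hence $\Theta\subset E$.
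\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{finite} there is a negative model $Z$ such that $\Theta=\Theta_Z$ and $\Theta$ is defined over $k(Z)$. Then $G=P_Z$ has positive rank, and it is a foliation by Lemma \ref{bracket}. Its conormal bundle $\Theta_Z$ is non-zero, has positive slopes and is annihilated by $D$.

For every higher negative model $Z'$, the space $P_{Z'}$ is the full preimage of $P_Z$. So $Q_{Z'}\to Q_Z$ is surjective, and (\ref{det}) gives $\deg Q_{Z'}\leq\deg Q_Z$. Proposition \ref{small} now forces $\deg Q_Z=0$, that is, $Q_Z=0$. Thus $G$ injects into $T_X$.

On every birational model $Z'$ dominating $Z$ we have $G_{Z'}=P_{Z'}$, so $\mu_{\min}(G_{Z'})\geq0$. This inequality passes to all birational models by (\ref{det}). Finally, Proposition \ref{bend} with $L=k(Z)$ and $\fg=G$ gives $\inf\deg G_{Z'}=0$.
\end{proof}

\section{Applications to holomorphic maps}
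\subsection{Degeneracy}
Let $k=\bC$. Let $I$ be a set of holomorphic maps $f:\{|z|>1\}\to X$ with an essential singularity at infinity. Such a map has infinite area near infinity, so its characteristic function satisfies $\log r=o(T_{f,H}(r))$.

\begin{proposition}\label{analytic}
If the union of the images of the $f\in I$ is Zariski dense, there is an exotic foliation $(Z,G)$ over $X$. Moreover, some of the $f\in I$ lift to maps tangent to $G$ whose images have Zariski dense union in $Z$.
\end{proposition}

\begin{proof}
The sets $\{f:\operatorname{im}f\not\subset Y\}$, for closed $Y\subsetneq X$, have the finite intersection property. Choose an ultrafilter on $I$ containing them; the words ``almost all'' will refer to it. Then $\bC(X)$ embeds in the ultrapower of the field of meromorphic functions on $\{|z|>1\}$. Let $K$ be the differential subfield which it generates for $D=d/dz$.

For each model $Z$ and almost all $f$ we get a holomorphic map $f_Z$ to $Z$. A given divisor of $Z$ contains the image of $f_Z$ for almost no $f$. For a line bundle $B$ on $Z$ put
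$$\deg B=\lim_f\ \lim_r\ \frac{T_{f_Z,B}(r)}{T_{f,H}(r)}.$$
The inner limit is taken along an ultrafilter of radii containing the complements of the sets of finite measure.

The logarithmic derivative lemma states that
$$m(r,g'/g)=O(\log^+T(r,g)+\log r)$$
outside such a set. It gives $T(r,g')\leq(2+o(1))T(r,g)+O(\log r)$. So each element of $K$ has characteristic at most $(C+o(1))T_{f,H}$, with $C$ independent of $f$, and all degrees are finite. By the First Main Theorem they form a movable class, with $\deg H=1$.

For $g\in K$, the function $\log^+\big(|Dg|/\max(1,|g|^2)\big)$ is a Weil function of an effective divisor $\Delta$ on a suitable model. The lifted maps do not meet $\Delta$, and their proximity function to $\Delta$ is at most $m(r,g'/g)$. So $\Delta$ is negligible, which is condition (3) of Definition \ref{field}. Theorem \ref{main} gives a null foliation $(Z,G)$ to which almost all the $f_Z$ are tangent.

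Suppose that its leaves are algebraic. After a birational modification, $G$ is defined by a morphism $\phi:Z\to B$ onto a projective manifold, and $G^\perp$ still has positive degree. As $D$ annihilates $\bC(B)$, almost all the maps $f_B$ are constant. So every line bundle on $B$ has degree zero. By generic smoothness, the zeros of $\phi^*K_B\to\det G^\perp$ lie over a divisor of $B$. Hence $\deg G^\perp=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems A and B]
For Theorem A, let $I$ be the set of all maps with an essential singularity. If $f$ is a non-constant entire curve, then $f\circ\exp$ belongs to $I$ and its image has the same Zariski closure. For Theorem B, take $I=\{f\}$. A Zariski dense entire curve in $X$ is not rational, so it has an essential singularity. Its lift is given by rational functions of its jets, hence is defined on all of $\bC$.
\end{proof}

Applying Theorem B to a resolution of the Zariski closure of an entire curve, and using Brody's theorem, we obtain a case of Lang's hyperbolicity conjecture.

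\begin{corollary}
Let $X$ be a complex projective variety. Suppose that every subvariety of positive dimension has a resolution which is of general type and over which there is no exotic foliation. Then $X$ is Kobayashi hyperbolic.
\end{corollary}

\subsection{The limit of the method}
The next statement is the analogue, for null foliations, of the obstruction found in \cite{DR}.

\begin{proposition}\label{converse}
Let $(Z,G)$ be a null foliation over $X$. Every section $P$ of $E^{GG}_{\ell,N}\Omega_X\otimes H^{-1}$ vanishes on the images of the germs of curves contained in a general leaf. In particular, the base locus of these jet differentials dominates $X$.
\end{proposition}

\begin{proof}
Lemma \ref{poles} does not involve $D$, so it applies to $L=\bC(Z)$ and $\fg=G$. Evaluate $P$ on the jet (\ref{arc}), and suppose that the result is a non-zero polynomial in the $u_{ij}$. By the transformation rule in the proof of Proposition \ref{bend}, its part of lowest degree is a non-zero rational section of a sum of bundles
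$$H^{-1}\otimes S^{a_1}G_{Z_0}^*\otimes\dots\otimes S^{a_\ell}G_{Z_0}^*.$$
By Lemma \ref{poles}, its poles are bounded by a divisor of degree $O(\varepsilon)$. But these bundles have $\mu_{\max}\leq-\deg H$ by (\ref{tensor}). This is impossible for small $\varepsilon$.
\end{proof}

\begin{question}
Does every exotic foliation come from a locally symmetric variety of higher rank? Is there one over a very general hypersurface of general type in $\bP^n$?
\end{question}

\section{Reductions modulo $p$}
\begin{proof}[Proof of Theorem C]
Spread $X$ out over a localization of a ring of integers. Let $I$ be the set of pairs $(v,f)$, where $v$ is a place of $\overline\bQ$ of good reduction and $f:C\to X_v$ is the normalization of a curve of genus at most one. Suppose that the conclusion fails. Then the sets
$$\{(v,f):\operatorname{char}v\geq p_0,\ f(C)\not\subset Y_v\},$$
for integers $p_0$ and closed $Y\subsetneq X$, have the finite intersection property. Choose an ultrafilter containing them.

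The ultraproduct of the function fields of the curves $C$ has characteristic zero and contains $\overline\bQ(X)$. Choose a non-zero regular vector field on each $C$. These fields define a derivation $D$. It is non-zero on $\overline\bQ(X)$, because each $f$ is birational onto its image. Let $K$ be the differential subfield generated by $\overline\bQ(X)$.

Each model $Z$ has good reduction at almost all $(v,f)$, and then receives a map $f_Z:C\to Z_v$. Put
$$\deg B=\lim\frac{\deg f_Z^*B}{\deg f^*H}.$$
For a function $g$ on $C$, the polar divisor of $Dg$ is at most twice that of $g$. This shows that all degrees are finite and that condition (3) of Definition \ref{field} holds. Effective divisors have non-negative degree, and $\deg H=1$. So $K$ is a polarized differential field over $X$, and Theorem \ref{main} gives a null foliation.
\end{proof}

\begin{remark}
The foliation obtained here need not be exotic. In characteristic $p$, the functions annihilated by $D$ include the $p$-th powers, which can have large degree. The last paragraph of the proof of Proposition \ref{analytic} is the only step which has no counterpart modulo $p$.
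\end{remark}

\begin{thebibliography}{BDHS}

\bibitem[AMP]{AMP} E. Aranda-Bricaire, C. H. Moog, J.-B. Pomet, \emph{A linear algebraic framework for dynamic feedback linearization}, IEEE Trans. Automat. Control 40 (1995).

\bibitem[BDHS]{BDHS} I. Ben Yaacov, P. Destic, E. Hrushovski, M. Szachniewicz, \emph{Globally valued fields: foundations}, preprint, 2024.

\bibitem[Bo]{Bo77} F. Bogomolov, \emph{Families of curves on a surface of general type}, Soviet Math. Dokl. 18 (1977).

\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun, T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).

\bibitem[Br]{Br03} M. Brunella, \emph{Subharmonic variation of the leafwise Poincar\'e metric}, Invent. Math. 152 (2003).

\bibitem[Ca]{Cad} B. Cadorel, \emph{Generalized algebraic Morse inequalities and Hasse-Schmidt jet differentials}, arXiv:2604.19207.

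\bibitem[CP]{CP} F. Campana, M. P\u aun, \emph{Foliations with positive slopes and birational stability of orbifold cotangent bundles}, Publ. Math. IH\'ES 129 (2019).

\bibitem[De1]{De11} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green-Griffiths-Lang conjecture}, Pure Appl. Math. Q. 7 (2011).

\bibitem[De2]{De15} J.-P. Demailly, \emph{Towards the Green-Griffiths-Lang conjecture}, in Analysis and Geometry, Springer Proc. Math. Stat. 127 (2015).

\bibitem[DR]{DR} S. Diverio, E. Rousseau, \emph{The exceptional set and the Green-Griffiths locus do not always coincide}, Enseign. Math. 61 (2015).

\bibitem[GKP]{GKP} D. Greb, S. Kebekus, T. Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. (2016).

\bibitem[GG]{GG80} M. Green, P. Griffiths, \emph{Two applications of algebraic geometry to entire holomorphic mappings}, The Chern Symposium 1979, Springer, 1980.

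\bibitem[GHX1]{GHX1} B. Guo, L. Hou, S.-Y. Xie, \emph{Entire curves on surfaces of log general type}, arXiv:2612.24584.

\bibitem[GHX2]{GHX2} B. Guo, L. Hou, S.-Y. Xie, \emph{A sharp second main theorem for entire curves on surfaces}, arXiv:2612.40979.

\bibitem[GHX3]{GHX3} B. Guo, L. Hou, S.-Y. Xie, \emph{Kobayashi hyperbolicity conjecture}, arXiv:2612.13488.

\bibitem[McQ1]{McQ98} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).

\bibitem[McQ2]{McQ08} M. McQuillan, \emph{Canonical models of foliations}, Pure Appl. Math. Q. 4 (2008).

\bibitem[MM]{MM} Y. Miyaoka, S. Mori, \emph{A numerical criterion for uniruledness}, Ann. of Math. 124 (1986).

\bibitem[Ro]{Rou} E. Rousseau, \emph{Degeneracy of holomorphic maps via orbifolds}, Bull. Soc. Math. France 140 (2012).

\bibitem[Sh]{Sh} T. Shioda, \emph{An example of unirational surfaces in characteristic $p$}, Math. Ann. 211 (1974).

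\end{thebibliography}

\end{document}
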